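\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PP}{\mathbf P^N}
\newcommand{\PB}{\mathsf P}
\newcommand{\JI}{J_{\mathrm I}}
\newcommand{\DD}{\mathbb D}
\newcommand{\Bbar}{\overline B}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dist}{\operatorname{dist}}

\title[Repelling cycles in higher dimension]
{Density of repelling periodic points for endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the repelling-density conjecture in every dimension. Let $f$ be
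an endomorphism of $\mathbf P^N$ of degree $d\geq2$ over a complete,
algebraically closed, non-Archimedean field of residue characteristic
$p$. Suppose that $p=0$ or $p>d^N$. We prove that one nonexceptional
classical point in the support of the equilibrium measure forces the
whole measure onto the classical points. The repelling periodic points
are then dense in the classical Julia set and equidistributed. For
$p=0$, this happens exactly when all Lyapunov exponents are positive.
For every $p>0$ and every $N\geq2$, the density statement is false in
general. We give an explicit polynomial endomorphism whose equilibrium
measure is carried by classical points and which has no repelling
periodic point. Over $\mathbf C_p$, its coefficients can be taken
rational.
\end{abstract}
\maketitle

\section{Introduction}

Fix a complete, algebraically closed field $K$ with a nontrivial
non-Archimedean absolute value, and let $p\geq0$ be its residue
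characteristic. An endomorphism $f$ of $\PP$ over $K$, given by forms of
degree $d\geq2$, has an \emph{equilibrium measure} $\mu_f$ on the
Berkovich projective space \cite{cl}. We call its support $J(f)$ the
\emph{Julia set}, and
\[
 \JI(f)=J(f)\cap\PP(K)
\]
the \emph{classical Julia set}.

A classical point $x$ with $f^n(x)=x$ is \emph{repelling} if all
eigenvalues of the differential $(f^n)'(x)$ have absolute value greater
than one. Let $\Rep(f)$ be the set of repelling periodic points that lie
in $J(f)$.

For $N=1$, every repelling point lies in $J(f)$, and $\JI(f)$ is the
locus where the iterates are not equicontinuous. The repelling-density
conjecture of Hsia \cite{hsia}, \cite[Conjecture~17.1]{survey} predicts
that $\JI(f)=\overline{\Rep(f)}$.

For $N\geq2$, our definitions follow complex dynamics, where this
equality is a theorem of Briend--Duval \cite{bd99}. Even over
$\mathbf C$, repelling points can lie outside the support of the measure
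\cite{hp}. The non-equicontinuity locus studied in \cite{ks} is too
large for the equality to hold. Indeed, if $g$ is a polynomial of degree
$d$ with a repelling cycle, that locus is nonempty for
$(z,w)\mapsto(g(z),w^d)$, a map with no repelling cycle.

\subsection{The main theorems and background}

A classical point is \emph{exceptional} if it belongs to a proper
algebraic subset $Z$ with $f^{-1}(Z)=Z$. For $N=1$, such points are
never in the Julia set. Over $\mathbf C$, a generic endomorphism has
none \cite{ds}.

We say that $f$ has \emph{tame monodromy} if it is separable and the
Galois group of the Galois closure of $K(\PP)/f^*K(\PP)$ has order not
divisible by $p$. This is automatic when $p=0$ or $p>d^N$. For
polynomial skew products, $p>d$ is enough, since the extension is then a
tower of extensions of degree $d$.

\begin{theorem}
\label{thm:main}
Let $N\geq1$, and let $f$ be an endomorphism of $\PP$ of degree $d\geq2$
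with tame monodromy. The following conditions are equivalent.
\begin{enumerate}
\item The set $\JI(f)$ contains a nonexceptional point.
\item The set $\Rep(f)$ is nonempty.
\item We have $\mu_f(\PP(K))=1$.
\end{enumerate}
If they hold, then
\begin{equation}
\label{eq:conclusion}
 \JI(f)=\overline{\Rep(f)}
 \qquad\text{and}\qquad
 \frac1{d^{Nn}}\sum_{\substack{x\in\Rep(f)\\ f^n(x)=x}}\delta_x
 \longrightarrow\mu_f ,
\end{equation}
where the closure is taken in $\PP(K)$. If they fail, there are a
hypersurface $Y$ and a constant $c>0$ such that, for every classical
$x\notin Y$, the open Berkovich ball of radius $c\dist(x,Y)$ about $x$
is disjoint from $J(f)$.
\end{theorem}

In particular, $\JI(f)=\overline{\Rep(f)}$ for every map with tame
monodromy and no exceptional Julia point. Tameness cannot be dropped.

\begin{theorem}
\label{thm:wild}
Let $p>0$ and $N\geq2$. Let $q\geq p$ be a power of $p$, and let
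$\pi\in K$ satisfy $0<|\pi|<1$ and $|q|\leq|\pi|^5$. Put
\[
 P(z)=\pi^{-3q}z^q(z-1)^q+\pi^{-1}z(z-1)^2+\pi z,\qquad
 Q(z,w)=w^{2q}+(\pi^{-1}z+\pi)w.
\]
Then
\[
 f(z,w_1,\ldots,w_{N-1})=\bigl(P(z),Q(z,w_1),\ldots,Q(z,w_{N-1})\bigr)
\]
extends to an endomorphism of $\PP$ of degree $2q$. It satisfies
$\mu_f(\PP(K))=1$, and no point of $\JI(f)$ is exceptional. However, $f$
has no repelling periodic point in $\PP(K)$.
\end{theorem}

One can always take $q=p$, which gives degree $2p$. Over $\mathbf C_p$,
the choice $q=p^5$, $\pi=p$ gives rational coefficients. Together the
two theorems say the following. For $N\geq2$, the equality
$\JI(f)=\overline{\Rep(f)}$ holds for all endomorphisms over $K$ without
exceptional Julia points if and only if $p=0$.

Our last result involves the smallest Lyapunov exponent of $\mu_f$,
\[
 \chi(f)=-\lim_{n\to\infty}\frac1n\int\log\bigl\|(f^n)'(x)^{-1}\bigr\|\,d\mu_f(x).
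\]

\begin{theorem}
\label{thm:exponent}
Let $f$ be an endomorphism of $\PP$ of degree at least two.
\begin{enumerate}
\item If $f$ has tame monodromy, then $\chi(f)\geq0$, and the conditions
of Theorem~\ref{thm:main} imply $\chi(f)>0$. When $p=0$, they are
equivalent to $\chi(f)>0$.
\item Let $K$ have characteristic zero, with $p$ arbitrary. If
$\mu_f(\PP(K))=1$ and $\chi(f)>0$, then \eqref{eq:conclusion} holds.
\end{enumerate}
\end{theorem}

The earlier non-Archimedean results known to us concern $N=1$. Hsia
\cite{hsia} approximated classical Julia points by periodic points.
B\'ezivin \cite{bezivin} reduced the conjecture over $\mathbf C_p$ to
the existence of one repelling cycle, and Okuyama \cite{okuyama} proved
it for maps with positive Lyapunov exponent. Truong \cite{truong} proved
it for cubic maps over $\mathbf C_p$. Fan--Nie--Wang \cite{fnw} then
proved it for all maps with coefficients algebraic over $\mathbf Q_p$.
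By Theorem~\ref{thm:wild}, their result has no counterpart for $N\geq2$.

The closest work is that of Favre--Rivera-Letelier
\cite[Theorems~B and~C, Corollary~D]{frl}. It contains the case $N=1$ of
Theorems~\ref{thm:main} and~\ref{thm:exponent}, under a weaker tameness
assumption. Their proof of the tame case goes through a rigidity theorem
for measures that charge a segment of the Berkovich line, and it uses
the tree structure of that line. They also exhibit a wild map whose
measure is carried by classical points and has exponent zero. The
polynomial $P$ above is of the same kind.

One case is left open for tame maps: we do not know whether $\JI(f)$ can
be nonempty and consist only of exceptional points.

\subsection{Outline of the proof}

We count the analytic inverse branches of $f^n$ on a ball, following
Lyubich \cite{lyubich}, Freire--Lopes--Ma\~n\'e \cite{flm}, and
Briend--Duval \cite{bd01}. Under tame monodromy, almost all branches
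exist on a ball that avoids enough postcritical hypersurfaces. Over
$\mathbf C$, an area estimate shows that most branches contract. No such
estimate exists over $K$, as maps with good reduction show.

Its replacement is a zero--one law. By the Schwarz lemma, every branch
sends a much smaller concentric ball into a tiny ball. If the smaller
ball has positive mass, mixing shows that tiny balls carry almost all of
$\mu_f$. The measure therefore lives on classical points. Most preimages
of the Gauss point of a ball must then lie in tiny balls, and the
maximum principle turns this into contraction.

In the counterexample, the logarithms of the horizontal and vertical
derivatives along a typical orbit are opposite simple random walks. Each
walk is unbounded above, which makes typical points classical. The two
are never positive together, which excludes repelling cycles.

Section~\ref{sec:measure} collects the properties of the measure.
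Section~\ref{sec:branches} proves the zero--one law and a criterion for
density. Sections~\ref{sec:tame} and~\ref{sec:wild} treat the tame and
wild cases.

\subsection*{Notation and conventions}

Put $D=d^N$ and $\mu=\mu_f$. We write $\PB$ for the Berkovich
analytification of $\PP$, a compact Hausdorff space \cite{ber90}. The
letter $L$ denotes a complete, algebraically closed extension of $K$.
Each point of $\PP(L)$ lies above a point of $\PB$, and every point of
$\PB$ arises in this way for some $L$. Preimages are counted with
multiplicity.

Let $\|X\|=\max_i|X_i|$. A \emph{unit chart} is one of the closed unit
polydisks $\{|X_i|=\|X\|\}$ of $\PB$, with its standard coordinates.
Distances and norms of tangent vectors are computed with the maximum
norm in unit charts; this is the chordal metric.

For $x\in\PP(K)$ and $0<\rho<1$, let $B(x,\rho)$ and $\Bbar(x,\rho)$ be
the open and closed Berkovich polydisks of radius $\rho$ about $x$. Each
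is contained in every unit chart that it meets. The open ones form a
neighborhood basis of $x$ in $\PB$. Without qualification, a
\emph{ball} is a set $B=\Bbar(x,\rho)$ with $\rho\in|K^\times|$. Two
balls are nested or disjoint. The Gauss point $\eta_B$ is the point
given by the supremum norm on $B$.

For $0<\eps<1$, define the open set
\[
 W_\eps=\bigcup_{x\in\PP(K)}B(x,\eps).
\]
Since $K$ is complete, $\PP(K)=\bigcap_\eps W_\eps$. In particular,
$\mu(\PP(K))=\lim_{\eps\to0}\mu(W_\eps)$.

\section{The equilibrium measure, exceptional points, and the exponent}
\label{sec:measure}

In this section and the next, $f$ is any separable endomorphism. The
construction of $\mu$ and the integrability of logarithms are known
\cite{cl,clt}. We give a short derivation, modeled on the complex one
\cite{ds}, because it also yields mixing and the uniform estimates that
we need.

\subsection{The averaging operator}

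Choose a homogeneous lift $F$ of $f$, and put
$G=\lim d^{-n}\log\|F^n\|$. Then $G\circ F=dG$, and $G-\log\|\cdot\|$
defines a continuous function on $\PB$; see \cite{ks}. Let $\gamma$
bound its absolute value.

For a function $\phi$ on $\PB$, set
\[
 \Lambda\phi(y)=\frac1D\sum_{f(x)=y}\phi(x).
\]
The sum is taken in $\PP(L)$, after choosing a point of $\PP(L)$ above
$y$, and does not depend on that choice.

For $a>0$, let $\cP(a)$ be the set of functions
\[
 u([X])=\frac1m\Bigl(\log\max_i|s_i(X)|-kG(X)\Bigr),
\]
where $m\geq1$ is an integer, the $s_i$ are finitely many forms of
degree $k$, not all zero, and $k/m\leq a$. Call $u$ \emph{finite} if the
$s_i$ have no common zero. It is then continuous.

Differences of finite functions with the same ratio $k/m$ form a
$\mathbf Q$-vector lattice. This lattice separates points and contains a
dense set of constants. By the Stone--Weierstrass theorem, it is dense
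in the continuous functions on $\PB$.

\begin{lemma}
\label{lem:class}
There are constants $C$ and $C_B$, one for each ball $B$, such that
every $u\in\cP(a)$ has the following properties.
\begin{enumerate}
\item We have $\Lambda u\in\cP(a/d)$, and $\Lambda u$ is finite if $u$ is.
\item $u(\eta_B)\geq\sup u-C_Ba$.
\item $\sup\Lambda u\geq\sup u-Ca$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $F$ is finite and flat of degree $dD$. The norm of
$\sum t_is_i$ under $F$ is a polynomial $\sum t^\alpha S_\alpha(Y)$, in
which each $S_\alpha$ is a form of degree $kD$. Gauss's lemma gives
\[
 \prod_{F(X)=Y}\max_i|s_i(X)|=\max_\alpha|S_\alpha(Y)|.
\]
Each preimage of $[Y]$ occurs $d$ times on the left, and $G(X)=G(Y)/d$.
Hence
\[
 \Lambda u([Y])=\frac1{mdD}\Bigl(\log\max_\alpha|S_\alpha(Y)|-kD\,G(Y)\Bigr),
\]
which proves (1).

On a ball of radius $\rho$, a polynomial of degree at most $k$ has
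supremum norm at least $\rho^k$ times its Gauss norm. This proves (2),
with $C_B=2\gamma+\log(1/\rho)$.

For (3), choose a classical point that is not a critical value. On a
small ball $B$ about it, $f$ has $D$ analytic inverses $g_j$. We may
assume that each image $g_j(B)$ lies in a unit chart, and each contains
a ball $B_j$. By the maximum principle, the absolute value of a
polynomial at $g_j(\eta_B)$ is at least its supremum on $B_j$. The
argument for (2) gives $u(g_j(\eta_B))\geq\sup u-C_{B_j}a$. Now average
over $j$.
\end{proof}

By (1) and density, $\Lambda$ preserves continuous functions.

\begin{proposition}
\label{prop:measure}
The measure $\mu$ has the following properties. Here $\phi$ is
continuous, $U$ is open, and $u\in\cP(a)$.
\begin{enumerate}
\item The integrals of $\phi$, $\one_U$, and $u$ are unchanged by
$\Lambda$.
\item If $\xi$ is an iterated preimage of the Gauss point of a ball,
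then
\[
 \Lambda^n\phi(\xi)\longrightarrow\int\phi\,d\mu,\qquad
 \liminf_n\Lambda^n\one_U(\xi)\geq\mu(U).
\]
\item $\Lambda^n\one_U\to\mu(U)$ in $L^1(\mu)$.
\item $\int u\,d\mu\geq\sup u-2Ca$. In particular, hypersurfaces have
measure zero.
\item The measure $\mu$ is invariant and mixing, and $f^{-1}(J(f))=J(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $u$ be finite, and put $c_n=\sup\Lambda^nu$. This sequence is
nonincreasing. By Lemma~\ref{lem:class}(1) and (3), its limit $c$ is at
least $\sup u-2Ca$. Lemma~\ref{lem:class}(2) gives
$\Lambda^nu(\eta_B)\to c$ for every ball $B$. If $f^j(\xi)=\eta_B$, then
\[
 0\leq c_n-\Lambda^nu(\xi)\leq D^j\bigl(c_n-\Lambda^{n+j}u(\eta_B)\bigr)
 \longrightarrow0.
\]
By density, $\Lambda^n\phi(\xi)$ converges for every continuous $\phi$
to a limit independent of $\xi$. This limit defines a Radon probability
measure. The same argument applies to the Gauss point of $\PB$, so the
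measure is the limit of the normalized pullbacks of that point. It is
therefore the measure $\mu$ of \cite{cl}.

This proves (2), together with (1) and (4) for continuous functions.
Since $\Lambda^nu\leq c_n$ and $\int\Lambda^nu\,d\mu=c$, we have
$\Lambda^nu\to c$ in $L^1(\mu)$. By density,
$\Lambda^n\phi\to\int\phi\,d\mu$ in $L^1(\mu)$.

The function $\one_U$ is the supremum of the directed family of
continuous functions $\phi$ with $0\leq\phi\leq\one_U$, and
$\Lambda\one_U$ is the supremum of the functions $\Lambda\phi$. As $\mu$
is Radon, (1) follows for $\one_U$. Then
$\|\Lambda^n(\one_U-\phi)\|_{L^1}=\int(\one_U-\phi)\,d\mu$, which gives
(3). A general $u\in\cP(a)$ is a decreasing limit of finite members of
$\cP(a)$: adjoin the forms $tX_j^k$ and let $t\to0$. This completes (1)
and (4).

For continuous $\psi$, we have
$\Lambda(\phi\cdot\psi\circ f)=\psi\Lambda\phi$. Thus
\begin{equation}
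\label{eq:adjoint}
 \int\phi\cdot(\psi\circ f)\,d\mu=\int\psi\,\Lambda\phi\,d\mu .
\end{equation}
Invariance and mixing follow, and so does $f(J(f))\subset J(f)$. Suppose
that $f(x)\in J(f)$, $\phi\geq0$, and $\phi(x)>0$. Then
$\Lambda\phi(f(x))>0$, so $\int\phi\,d\mu=\int\Lambda\phi\,d\mu>0$.
Hence $x\in J(f)$.
\end{proof}

\subsection{Exceptional points}

\begin{lemma}
\label{lem:exceptional}
If $\JI(f)$ contains a nonexceptional point, then it is Zariski dense.
Every exceptional point is critical for some iterate of $f$.
\end{lemma}

\begin{proof}
We have $f^{-1}(\JI(f))=\JI(f)$, and $f$ is open for the Zariski
topology. The Zariski closure $Z$ of $\JI(f)$ therefore satisfies
$f^{-1}(Z)=Z$. This proves the first assertion.

Now let $Z$ be any proper algebraic subset with $f^{-1}(Z)=Z$. The map
$f$ permutes its irreducible components, so some $f^n$ fixes each of
them. Let $Z_0$ be a component, of dimension $r<N$. A general point of
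$Z_0$ lies on no other component, so all its preimages under $f^n$ lie
in $Z_0$. The restriction of $f^n$ to $Z_0$ has degree $d^{rn}<D^n$.
Hence one of these preimages is critical. Since $f^n$ is finite, the
critical points of $f^n$ in $Z_0$ form a closed subset of dimension $r$,
which must be $Z_0$.
\end{proof}

\subsection{The smallest Lyapunov exponent}

Assume here that $d\ne0$ in $K$. This holds under tame monodromy,
because $D$ divides the order of the Galois group. Put
\[
 \theta_n(x)=\log\|(f^n)'(x)^{-1}\|,
\]
with the value $+\infty$ at critical points of $f^n$.

\begin{lemma}
\label{lem:theta}
Each $\theta_n$ is integrable, and the sets $\{\theta_n<t\}$ are open.
For every ball $B$, the difference
$\Lambda^n\theta_n(\eta_B)-\int\theta_n\,d\mu$ is bounded independently
of $n$.
\end{lemma}

\begin{proof}
A tangent vector at $[X]$ is the class of a vector $V$ modulo $X$, and
its norm is $\|X\wedge V\|/\|X\|^2$. By Euler's identity, the Jacobian
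matrix $(F^n)'(X)$ is singular exactly above the critical set. Let
$A_n(X)$ be its adjugate, and let $e_0,\ldots,e_N$ be the standard
basis. Off the critical set,
\[
 \|(f^n)'([X])^{-1}\|=
 \frac{\|F^n(X)\|\,\max_i\|X\wedge A_n(X)e_i\|}{\|X\|^2\,|\det(F^n)'(X)|}.
\]
Therefore $\theta_n=u_n-v_n+w_n$, where $u_n,v_n\in\cP((N+1)d^n)$ and
$w_n$ is continuous with $|w_n|\leq3\gamma$. This gives the first two
assertions.

The functions $\Lambda^nu_n$ and $\Lambda^nv_n$ belong to $\cP(N+1)$.
For a function in this class, both its value at $\eta_B$ and its
integral are within a fixed constant of its supremum, by
Lemma~\ref{lem:class}(2) and Proposition~\ref{prop:measure}(4). The last
assertion follows from Proposition~\ref{prop:measure}(1).
\end{proof}

The sequence $\int\theta_n\,d\mu$ is subadditive, so
$\chi(f)=-\inf_n\frac1n\int\theta_n\,d\mu$. Thus $\chi(f)>0$ if and only
if $\int\theta_n\,d\mu<0$ for some $n$.

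\section{Inverse branches, the zero--one law, and the density criterion}
\label{sec:branches}

Fix a hypersurface $\Sigma=\{\sigma=0\}$, of degree $\kappa$, containing
the critical values of $f$ and the coordinate hyperplanes. A
\emph{branch of order $n$} on a ball $B$ is an analytic map $g:B\to\PB$
such that
\[
 f^n\circ g=\mathrm{id},\qquad
 f^j(g(B))\cap\Sigma=\varnothing\quad(0\leq j\leq n).
\]
The map $f^n$ is \'etale along $g(B)$. By the identity theorem, distinct
branches of order $n$ take distinct values at every point of $B(L)$.

Let $b_n=b_n(B)$ be the number of branches of order $n$. If $g$ has
order $n$, then $f\circ g$ has order $n-1$. Hence $b_n\leq Db_{n-1}$,
and we may define
\[
 \beta(B)=\lim_{n\to\infty}D^{-n}b_n=\inf_nD^{-n}b_n .
\]
This quantity does not decrease when $B$ is replaced by a smaller ball.

\begin{lemma}
\label{lem:schwarz}
Let $g$ be a branch on $B=\Bbar(x,\rho)$. Then $g(B)$ lies in a unit
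chart. Write $g=(g_1,\ldots,g_N)$ in that chart, and put
$r(g)=\max_j\sup_B|g_j-g_j(x)|\leq1$. Let $0<\eps<1$.
\begin{enumerate}
\item The map $g$ is Lipschitz with constant $r(g)/\rho$, and
$g(B(x,\eps\rho))\subset B(g(x),\eps)$.
\item If $g(\eta_B)\in B(x',\eps)$ for a classical point $x'$, then
$g(B)\subset B(x',\eps)$ and $r(g)<\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $g$ avoids the coordinate hyperplanes. The functions
$(X_i/X_j)\circ g$ are therefore units on $B$, and so have constant
absolute value. Thus $g(B)$ lies in a unit chart. Part (1) is Cauchy's
estimate. Part (2) holds because $|g_j-x'_j|$ attains its maximum on $B$
at $\eta_B$.
\end{proof}

The next statement is the zero--one law.

\begin{proposition}
\label{prop:zeroone}
Let $B=\Bbar(x,\rho)$ be a ball, and let $0<\eps<1$. If
$\mu(B(x,\eps\rho))>0$, then $\mu(W_\eps)\geq\beta(B)$.
\end{proposition}

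\begin{proof}
By Lemma~\ref{lem:schwarz}(1), every branch on $B$ maps $B(x,\eps\rho)$
into $W_\eps$. Hence
\[
 \Lambda^n\one_{W_\eps}\geq D^{-n}b_n\geq\beta(B)
 \qquad\text{on }B(x,\eps\rho)
\]
for every $n$. By Proposition~\ref{prop:measure}(3), the left side
converges in $L^1(\mu)$ to the constant $\mu(W_\eps)$.
\end{proof}

We next turn branches into repelling points. Let $R_n$ be the set of
points of $\Rep(f)$ fixed by $f^n$.

\begin{lemma}
\label{lem:count}
If $\mu(\PP(K))=1$, then every ball $B$ satisfies
\[
 \liminf_{n\to\infty}D^{-n}\#(R_n\cap B)\geq\beta(B)\mu(B).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu(B)>0$, so that $B$ meets $\JI(f)$. Let $\rho$ be
the radius of $B$, and put $U=B\cap W_\rho$. This is the union of the
open balls of radius $\rho$ contained in $B$. It is open, and
$\mu(U)=\mu(B)$.

Let $g$ be a branch of order $n$ with $g(\eta_B)\in U$. By
Lemma~\ref{lem:schwarz}, $g$ is a strict contraction of $B(K)$ into
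itself. Its fixed point $x_g$ is fixed by $f^n$. Since $(f^n)'(x_g)$ is
the inverse of $g'(x_g)$ and $\|g'(x_g)\|<1$, the point $x_g$ is
repelling. The images under $g,g^2,\ldots$ of a point of $B\cap\JI(f)$
stay in $J(f)$ and converge to $x_g$. Thus $x_g\in R_n\cap B$. Distinct
branches give distinct points.

To count these branches, fix $m\leq n$ and a point $y\in B(L)$ above
$\eta_B$. As $h$ runs over the branches of order $m$, the points $h(y)$
have $D^{n-m}b_m$ preimages under $f^{n-m}$. Among them are the $b_n$
distinct points $g(y)$, where $g$ has order $n$. Therefore
\[
 \#(R_n\cap B)\geq
 D^{n-m}\sum_h\Lambda^{n-m}\one_U(h(\eta_B))-\bigl(D^{n-m}b_m-b_n\bigr).
\]
Divide by $D^n$ and apply Proposition~\ref{prop:measure}(2) at each
$h(\eta_B)$. We obtain
\[
 \liminf_nD^{-n}\#(R_n\cap B)\geq
 D^{-m}b_m\,\mu(B)-\bigl(D^{-m}b_m-\beta(B)\bigr).
\]
Letting $m\to\infty$ proves the lemma.
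\end{proof}

\begin{theorem}
\label{thm:criterion}
Suppose that $\mu(\PP(K))=1$ and that, for $\mu$-almost every $x$, we
have $\beta(\Bbar(x,\rho))\to1$ as $\rho\to0$. Then
\eqref{eq:conclusion} holds.
\end{theorem}

\begin{proof}
Put $\nu_n=D^{-n}\sum_{x\in R_n}\delta_x$. The map $f^n$ has
$1+d^n+\cdots+d^{Nn}$ fixed points, counted with multiplicity. Hence
$\limsup\nu_n(\PB)\leq1$.

Let $\phi\geq0$ be continuous, and let $0<\eps<1$. Almost every point is
the center of a ball $B$ with $\beta(B)>1-\eps$ on which $\phi$ varies
by less than $\eps$. The corresponding open balls cover a set of full
measure. By inner regularity, the union of finitely many of the balls
$B$ has measure greater than $1-\eps$. After discarding those contained
in others, we may take them disjoint. Lemma~\ref{lem:count} gives
\[
 \liminf_n\int\phi\,d\nu_n
 \geq(1-\eps)\sum_B\mu(B)\min_B\phi
 \geq(1-\eps)\Bigl(\int\phi\,d\mu-\eps-\eps\sup\phi\Bigr).
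\]
Let $\eps\to0$, and apply the result to both $\phi$ and
$\sup\phi-\phi$. This shows that $\nu_n\to\mu$.

An open ball about a point of $\JI(f)$ has positive measure, so it meets
$R_n$ for all large $n$. Conversely, $\JI(f)$ is closed in $\PP(K)$ and
contains $\Rep(f)$.
\end{proof}

\section{The tame case}
\label{sec:tame}

Throughout this section, $f$ has tame monodromy. We first show that
$\beta$ is close to one away from the hypersurfaces
\[
 \Sigma_\ell=\Sigma\cup f(\Sigma)\cup\cdots\cup f^\ell(\Sigma).
\]

\subsection{Counting the branches}

We use the following theorem of Berkovich \cite[\S6.3]{ber93}. Over a
complete, algebraically closed field of residue characteristic $p$, a
finite \'etale Galois cover of a closed disk is trivial if its degree is
not divisible by $p$.

\begin{lemma}
\label{lem:split}
A finite \'etale Galois cover of a ball, of degree not divisible by $p$,
is a disjoint union of copies of the ball.
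\end{lemma}

\begin{proof}
Identify the ball with the unit polydisk. Let $T$ be its Tate algebra,
and let $A$ be the finite \'etale $T$-algebra of the cover. Taylor
expansion at a point above the origin gives a $T$-algebra homomorphism
$\tau:A\to K[[z_1,\ldots,z_N]]$. For $a\in A$, write
$\tau(a)=\sum a_j$, with $a_j$ homogeneous of degree $j$.

Choose $v\in L^N$ above the Gauss point. The pullback of the cover to
the closed unit disk over $L$ by $t\mapsto tv$ is trivial, by
Berkovich's theorem applied to its components. Hence $\sum a_j(v)t^j$
converges on that disk, so $|a_j(v)|\to0$. But $|a_j(v)|$ is the Gauss
norm of $a_j$. Thus $\tau(a)\in T$, and $\tau$ is a section. A Galois
cover with a section is trivial.
\end{proof}

\begin{proposition}
\label{prop:bezout}
If a ball $B$ is disjoint from $\Sigma_\ell$, then $b_\ell(B)=D^\ell$
and
\[
 \beta(B)\geq1-\kappa d^{-\ell}.
\]
\end{proposition}

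\begin{proof}
We have $b_0=1$. Let $g$ be a branch of order $n-1$. Over the complement
of $\Sigma$, the map $f$ is a finite \'etale cover. By
Lemma~\ref{lem:split}, the pullback of its Galois closure by $g$ is
trivial. Hence there are $D$ analytic maps $h:B\to\PB$ with
$f\circ h=g$.

As $g$ varies, we obtain $Db_{n-1}$ sections of $f^n$ over $B$. Their
images are disjoint, because $f^n$ is \'etale along each of them. The
branches of order $n$ are the sections that avoid $\Sigma$. If
$n\leq\ell$, all of them do, which proves that $b_\ell=D^\ell$.

For general $n$, consider a section $h$ that meets $\Sigma$. Identify
$B$ with the unit polydisk. Since the Tate algebra is factorial, we can
write $h=[h_0:\cdots:h_N]$ with analytic functions having no common
zero. The function $\sigma(h_0,\ldots,h_N)$ has a zero. It is not
identically zero, since $B\not\subset f^n(\Sigma)$. After scaling to
norm one, its reduction is therefore a nonconstant polynomial.

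The residue field is infinite. We can thus choose a line $E$ through the
center of $B$, not contained in $f^n(\Sigma)$, on whose reduction all
these finitely many polynomials remain nonconstant. Each section that
meets $\Sigma$ then does so above a classical point of $E\cap B$. This
gives distinct points of the finite set $\Sigma\cap f^{-n}(E)$. That set
is cut out by one form of degree $\kappa$ and $N-1$ forms of degree
$d^n$. By B\'ezout's theorem,
\[
 Db_{n-1}-b_n\leq\kappa d^{(N-1)n}=\kappa D^nd^{-n}.
\]
Dividing by $D^n$ and summing over $n>\ell$ gives the bound on
$\beta(B)$.
\end{proof}

\subsection{Density of the repelling points}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (3) fails. Choose $\eps$ with $\mu(W_\eps)<1$, and then
$\ell$ with $1-\kappa d^{-\ell}>\mu(W_\eps)$. Put $Y=\Sigma_\ell$. Let
$x\notin Y$ be classical, and let $\rho\in|K^\times|$ be less than
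$\dist(x,Y)$. Proposition~\ref{prop:bezout} gives
$\beta(\Bbar(x,\rho))>\mu(W_\eps)$. By Proposition~\ref{prop:zeroone},
the open ball $B(x,\eps\rho)$ has measure zero, so it is disjoint from
$J(f)$. This proves the last assertion of the theorem, with $c=\eps$. In
particular, $\JI(f)\subset Y$, and (1) fails by
Lemma~\ref{lem:exceptional}. Thus (1) implies (3).

Suppose that (3) holds. By Proposition~\ref{prop:measure}(4), almost
every point $x$ lies outside all the $\Sigma_\ell$. For such $x$,
Proposition~\ref{prop:bezout} gives $\beta(\Bbar(x,\rho))\to1$.
Theorem~\ref{thm:criterion} now gives \eqref{eq:conclusion}, and hence
(2).

Finally, a repelling periodic point is critical for no iterate. It is
nonexceptional by Lemma~\ref{lem:exceptional}, so (2) implies (1).
\end{proof}

\subsection{The sign of the exponent}

\begin{lemma}
\label{lem:upper}
There is a constant $C'$ such that, for all $0<\eps<1$,
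\[
 \limsup_{n\to\infty}\int\theta_n\,d\mu\leq C'+\mu(W_\eps)\log\eps .
\]
\end{lemma}

\begin{proof}
Fix a ball $B$ of radius $\rho$, a point $y\in B(L)$ above $\eta_B$, and
$\rho'\in|K^\times|$ with $\rho'<\rho$. Let $B'$ be the ball over $L$
with center $y$ and radius $\rho'$. By Cauchy's estimate, a nonzero
polynomial over $K$ has constant nonzero absolute value on $B'$. Hence
$B'$ meets no hypersurface defined over $K$.

Apply Proposition~\ref{prop:bezout} over $L$. Every preimage of $y$
under $f^n$ is $g(y)$ for a branch $g$ on $B'$. By
Lemma~\ref{lem:schwarz},
\[
 \theta_n(g(y))=\log\|g'(y)\|\leq\log(r(g)/\rho')\leq\log(1/\rho').
\]
Suppose that $g(y)$ lies above a point of $B(x,\eps)$, with
$x\in\PP(K)$. The functions $g_j-x_j$ have no zero on $B'$, since such a
zero would lie on the image under $f^n$ of a hyperplane defined over
$K$. Their absolute values are therefore constant, and less than $\eps$.
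Thus $r(g)<\eps$. Averaging over the preimages gives
\[
 \Lambda^n\theta_n(\eta_B)\leq
 \log(1/\rho')+\Lambda^n\one_{W_\eps}(\eta_B)\log\eps .
\]
We conclude by Lemma~\ref{lem:theta} and
Proposition~\ref{prop:measure}(2).
\end{proof}

\begin{lemma}
\label{lem:lower}
If $p=0$, then $\{\theta_n<\log\eps\}\subset W_\eps$ for all $n\geq1$
and $0<\eps<1$.
\end{lemma}

\begin{proof}
Suppose that $\theta_n(\xi)<\log\eps$ and $\xi\notin W_\eps$. In a unit
chart containing $\xi$, some coordinate, say $z_1$, satisfies
$|z_1-c|(\xi)\geq\eps$ for all $c\in K$. Let $t$ be the value of $z_1$
at $\xi$, and let $L$ be the completion of an algebraic closure of the
completed field $\widehat{K(t)}$.

The set $\{\theta_n<\log\eps\}$ is open. Its inverse image in the
Berkovich polydisk $\{z_1=t\}$ over $L$ is nonempty, so it contains an
$L$-point $y=(t,y_2,\ldots,y_N)$. By density, we may take the $y_j$
algebraic over $K(t)$. Put $M=K(y)$, and let $\partial$ be the extension
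of $d/dt$ to $M$. We claim that
\begin{equation}
\label{eq:derivation}
 |\partial a|\leq|a|/\eps\qquad\text{for all }a\in M.
\end{equation}

View $M$ as the function field of a curve over $K$, mapped to
$\mathbf P^1$ by $t$, and let $a\ne0$. For $r\in|K^\times|$ with
$r<\eps$, the closed disk of radius $r$ about $t$ in $L$ contains no
point of $K$. It therefore contains no branch value, and no image of a
zero or pole of $a$. Since $p=0$, the cover is trivial over this disk.
On the sheet through the point given by $M\subset L$, the function $a$
is a unit. Its value at the center is $a$, and its derivative there is
$\partial a$. Cauchy's estimate gives $|\partial a|\leq|a|/r$, and
\eqref{eq:derivation} follows.

The tangent vector $\partial y$ has norm at least one, as
$\partial t=1$. Its image under $(f^n)'(y)$ is $\partial(f^n(y))$, which
has norm at most $1/\eps$ by \eqref{eq:derivation}. Thus
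$\theta_n(y)\geq\log\eps$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}(1)]
By Lemma~\ref{lem:upper}, the integrals $\int\theta_n\,d\mu$ are bounded
above, so $\chi(f)\geq0$. If $\mu(\PP(K))=1$, the same lemma shows that
they tend to $-\infty$, so $\chi(f)>0$.

Conversely, let $p=0$ and $\chi(f)>0$. Choose $A>0$ with
$\|f'\|\leq e^A$ on $\PB$. Then $\theta_n\geq-nA$, and
Lemma~\ref{lem:lower} gives
\[
 \int\theta_n\,d\mu\geq-nA\,\mu(W_\eps)+\log\eps .
\]
Dividing by $n$, we find that $\mu(W_\eps)\geq\chi(f)/A$ for every
$\eps$. Hence $\mu(\PP(K))>0$, and $\JI(f)$ lies in no hypersurface. By
the last assertion of Theorem~\ref{thm:main}, its three conditions hold.
\end{proof}

\section{The wild case}
\label{sec:wild}

We now drop the assumption of tame monodromy. A positive exponent can
take its place when the measure lives on classical points. The example
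of Theorem~\ref{thm:wild} shows that some such assumption is needed.

\subsection{Maps with positive exponent}

The following argument is the usual construction of inverse branches
along typical backward orbits, as in \cite{bd99} and, for $N=1$,
\cite{frl}.

\begin{proof}[Proof of Theorem~\ref{thm:exponent}(2)]
We verify the hypothesis of Theorem~\ref{thm:criterion}. Choose $m$ with
$\int\theta_m\,d\mu<0$, and put $h=f^m$. In unit charts about $x$ and
$h(x)$, the Taylor coefficients of $h$ of degree $j$ are bounded by
$C_1^j$, with $C_1$ independent of $x$. The inverse function theorem
therefore gives $c_1>0$ with the following property. If $x$ is classical
and $\lambda=e^{\theta_m(x)}<\infty$, then $h$ has a $\lambda$-Lipschitz
analytic inverse, sending $h(x)$ to $x$, on the polydisk of radius
$c_1/\max\{1,\lambda\}^2$ about $h(x)$.

The measure $\mu$ is carried by a countable union of compact subsets of
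$\PP(K)$. Form a random backward orbit $(y_j)_{j\geq0}$: choose $y_0$
with law $\mu$, and choose $y_{j+1}$ uniformly among the preimages of
$y_j$ under $h$. By Proposition~\ref{prop:measure}, this process is
stationary and ergodic; it is the natural extension of $(h,\mu)$.

Put $\Sigma'=\bigcup_{i=0}^mf^{-i}(\Sigma)$. The distance to $\Sigma'$
is at least the normalized absolute value of a defining form, so
$\log\dist(\cdot,\Sigma')$ is integrable. By Birkhoff's theorem, almost
surely,
\[
 \frac1j\sum_{i=1}^j\theta_m(y_i)\longrightarrow\int\theta_m\,d\mu<0,\qquad
 \theta_m(y_j)=o(j),\qquad \log\dist(y_j,\Sigma')=o(j).
\]
Set $\rho_j=\rho\exp\sum_{i=1}^j\theta_m(y_i)$. If $\rho$ is small
enough, depending on the orbit, then for every $j\geq0$,
\[
 \rho_j<\dist(y_j,\Sigma'),\qquad
 \rho_j\leq c_1\min\{1,e^{-2\theta_m(y_{j+1})}\}.
\]
Composing the local inverses gives, for every $j$, a branch of order
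$mj$ on $\Bbar(y_0,\rho)$ that sends $y_0$ to $y_j$.

Given $y_0=x$, the probability that such branches exist for a fixed
$\rho$ is at most $\inf_jD^{-mj}b_{mj}=\beta(\Bbar(x,\rho))$. For almost
every $x$, this probability tends to one as $\rho\to0$.
\end{proof}

\subsection{The counterexample}

Let $f$ be the map of Theorem~\ref{thm:wild}. Its degree is
$d=2q\geq4$. Its terms of top degree are $\pi^{-3q}z^d$ and the $w_i^d$,
so it extends to an endomorphism of $\PP$. Put
\[
 \tau=|\pi|,\qquad R=\tau^{-1/(d-1)},\qquad
 \DD_+=\{|z|\leq\tau^3\},\qquad \DD_-=\{|z-1|\leq\tau^3\},
\]
and let $V\subset\PB$ be the polydisk
$\{|z|\leq1,\ |w_1|,\ldots,|w_{N-1}|\leq R\}$.

\begin{lemma}
\label{lem:example}
The following statements hold.
\begin{enumerate}
\item Every point of the closed unit disk has $q$ preimages under $P$ in
$\DD_+$, and its other $q$ preimages are in $\DD_-$.
\item We have $f^{-1}(V)\subset V$, and every periodic point in $K^N$
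lies in $V$.
\item If $z\in\DD_\pm$ and $|w|\leq R$, then
\[
 |P'(z)|=\tau^{\mp1},\qquad |\partial_wQ(z,w)|=\tau^{\pm1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials $P(\pi^3\zeta)$ and $P(1+\pi^3\zeta)$ have integral
coefficients. Their reductions are $(-1)^q\zeta^q$ and $\zeta^q$. This
proves (1).

If $|z|>1$, then $|P(z)|=\tau^{-3q}|z|^d>|z|$. If $|z|\leq1$ and
$|w|>R$, then $|Q(z,w)|=|w|^d>|w|$. The hyperplane at infinity is mapped
to itself. These facts prove (2).

For (3), write
\[
 P'(z)=q\pi^{-3q}\bigl(z(z-1)\bigr)^{q-1}(2z-1)+\pi^{-1}(z-1)(3z-1)+\pi .
\]
On both disks, the first term has norm at most
$|q|\tau^{-3}\leq\tau^2$. The second term has norm $\tau^{-1}$ on
$\DD_+$ and at most $\tau^2$ on $\DD_-$. This gives the values of
$|P'|$. Next,
\[
 \partial_wQ=2qw^{d-1}+\pi^{-1}z+\pi .
\]
The first term has norm at most $|q|\tau^{-1}\leq\tau^4$. The second has
norm at most $\tau^2$ on $\DD_+$, and norm $\tau^{-1}$ on $\DD_-$. This
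gives the values of $|\partial_wQ|$.
\end{proof}

The matrix $f'$ is triangular, with diagonal entries $P'(z)$ and
$\partial_wQ(z,w_i)$. It is thus invertible on $f^{-1}(V)$. In
particular, $f$ is separable, and Section~\ref{sec:measure} applies.

Choose a continuous function $s$ on $\PB$ that equals $\pm1$ on the part
of $f^{-1}(V)$ where $z\in\DD_\pm$. Put
\[
 S_n=\sum_{j=0}^{n-1}s\circ f^j,\qquad
 \mathcal K=\bigcap_{n\geq0}f^{-n}(V).
\]

\begin{lemma}
\label{lem:walk}
The measure $\mu$ is supported on $\mathcal K$. For $\mu$-almost every
$\xi$, the sequence $S_n(\xi)$ is unbounded above and unbounded below.
\end{lemma}

\begin{proof}
The sets $f^{-n}(V)$ are compact and decreasing, and $V$ contains a
ball. Proposition~\ref{prop:measure}(2) gives $J(f)\subset\mathcal K$.

By Lemma~\ref{lem:example}(1), $\Lambda s=0$ on $V$. Hence
\eqref{eq:adjoint} gives $\int s\cdot(\psi\circ f)\,d\mu=0$ for every
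continuous $\psi$. By invariance, every nonempty product of functions
$s\circ f^j$ with distinct indices has integral zero. These functions
are therefore independent, uniformly distributed signs, and $S_n$ is a
simple random walk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
The hyperplane at infinity is critical, so it contains no repelling
point. Let $x\in K^N$ be fixed by $f^n$. Then $x\in\mathcal K$. By
Lemma~\ref{lem:example}(3), one eigenvalue of $(f^n)'(x)$ has absolute
value $\tau^{-S_n(x)}$, and the other $N-1$ have absolute value
$\tau^{S_n(x)}$. These numbers cannot both exceed one. Thus $f$ has no
repelling periodic point.

For a point $\zeta$ of the Berkovich affine line, put
$\rad\zeta=\inf_{c\in K}|z-c|(\zeta)$. This radius vanishes exactly at
classical points. Suppose that a polynomial $T$ satisfies $|T'|=\lambda$
throughout a closed disk containing $\zeta$. It maps each subdisk of
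radius $r$ onto a disk of radius at least $\lambda r$. Since $\zeta$ is
represented by a decreasing sequence of such subdisks,
\begin{equation}
\label{eq:radius}
 \rad T(\zeta)\geq\lambda\rad\zeta .
\end{equation}

Let $\xi\in\mathcal K$ be such that $S_n(\xi)$ is unbounded in both
directions. Applying \eqref{eq:radius} to $P$ along the orbit gives
\[
 1\geq\rad z(f^n(\xi))\geq\tau^{-S_n(\xi)}\rad z(\xi).
\]
As $S_n(\xi)$ is unbounded above, $z(\xi)$ is a classical point $z_0$.
The maps $Q(P^j(z_0),\cdot)$ are then polynomials over $K$, and
\eqref{eq:radius} applies to them. For each $i$, it gives
\[
 R\geq\rad w_i(f^n(\xi))\geq\tau^{S_n(\xi)}\rad w_i(\xi).
\]
As $S_n(\xi)$ is unbounded below, each $w_i(\xi)$ is classical. Hence
$\xi\in K^N$, and Lemma~\ref{lem:walk} gives $\mu(\PP(K))=1$.

Finally, $f'$ is invertible on the forward invariant set $\mathcal K$.
No point of $\JI(f)$ is therefore critical for an iterate, and none is
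exceptional by Lemma~\ref{lem:exceptional}.
\end{proof}

\end{document}
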